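\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bo}{\mathbf{o}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
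\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Uniqueness of tangent cones of Einstein $5$-manifolds]{Uniqueness of tangent cones of Einstein $5$-manifolds via a gradient inequality on bubble trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that tangent cones are unique in dimension five, with no assumption on their cross-sections:
\begin{itemize}
\item a noncollapsed limit of $5$-manifolds with bounded Ricci curvature has a unique tangent cone at \emph{every} point, and
\item \emph{every} complete Ricci-flat $5$-manifold with Euclidean volume growth has a unique tangent cone at infinity.
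\end{itemize}
Huang and Ozuch proved these statements when one tangent cone splits off a line. Colding and Minicozzi proved them for Einstein metrics when one tangent cone has a smooth cross-section.

The main step is a gradient inequality for the Einstein--Hilbert functional near an arbitrary positive Einstein $4$-orbifold, which remains valid while trees of Ricci-flat bubbles form. Its proof uses a recent path selection theorem for functions with exponential-polynomial expansions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider complete pointed Riemannian $n$-manifolds $(M_i,g_i,x_i)$ satisfying
\begin{equation}\label{eq:noncollapsed}
|\Ric(g_i)|\le n-1,\qquad \Vol(B_1(x_i))\ge v>0,
\end{equation}
for instance noncollapsed Einstein manifolds. A subsequence converges in the Gromov--Hausdorff sense to a metric space $X$. The limits of the blow-ups of $X$ at a point are metric cones \cite{CC96,CC97}, called \emph{tangent cones}. The blow-downs of a Ricci-flat manifold with Euclidean volume growth likewise subconverge to cones. In both cases the cone is obtained by compactness, and it is a basic problem to decide whether it depends on the sequence of scales.

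In dimension $4$ it does not, since the limits are orbifolds and the ends are asymptotically locally Euclidean (ALE) \cite{And89,BKN,CN}. This article settles the problem in dimension $5$.

\subsection{Background}

\subsubsection{Uniqueness of tangent cones}
Cheeger and Tian \cite{CT} proved uniqueness at infinity under curvature decay and integrability assumptions. Colding and Minicozzi \cite{CM} proved uniqueness for Einstein metrics, locally and at infinity, as soon as one cross-section is smooth. For polarized K\"ahler--Einstein limits, singular cross-sections were treated by Donaldson and Sun \cite{DS}. Under \eqref{eq:noncollapsed} alone, uniqueness holds $\cH^{n-4}$-almost everywhere \cite{JN,CJN}.

When $n=5$, the codimension four theorem \cite{CN} implies that every cross-section is an Einstein $4$-orbifold with isolated singularities. Huang and Ozuch \cite{HO} showed that spherical $4$-orbifolds are isolated among Einstein orbifolds. They deduced that a tangent cone which splits off a line is unique. This leaves a countable set of points of $X$ untreated. At those points, and at infinity, the open case is that of a cross-section which is singular but is not a spherical suspension. Such orbifolds need not be isolated. K\"ahler--Einstein del Pezzo orbifolds can move in continuous families and can be limits of smooth Einstein metrics \cite{OSS}.

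\subsubsection{Gradient inequalities and bubbling}
For a smooth cross-section which is not isolated, \cite{CM} uses a \L ojasiewicz--Simon inequality. Near a singular cross-section one has to allow metrics in which the singular points are replaced by trees of Ricci-flat ALE spaces \cite{Ban,AC}. Biquard \cite{Biq} and, for general trees, Ozuch \cite{Oz} reduced the Einstein equation in this situation to finite dimensions. The reduced problem need not be analytic where the gluing scales vanish, so the classical \L ojasiewicz inequality does not apply to it.

Gradient inequalities are known near a single ALE space \cite{DO}, and near simple bubble trees in other variational problems, see for instance \cite{MRS}. The closest earlier result is in the preprint \cite{OAI}. It proves a path selection theorem for functions of several diverging neck lengths. It deduces that the renormalized Einstein--Hilbert functional of a degenerating Ricci-flat tree is $o(M)$, where $M$ is a scale-invariant norm of the Ricci tensor.

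\subsection{Main results}

\subsubsection{Tangent cones in dimension five}
Our first two theorems remove the splitting hypothesis of \cite{HO}.

\begin{theorem}[Uniqueness at every point]\label{thm:local}
Let $X$ be a pointed Gromov--Hausdorff limit of complete $5$-manifolds satisfying \eqref{eq:noncollapsed}. Then $X$ has a unique tangent cone at each of its points.
\end{theorem}

\begin{theorem}[Uniqueness at infinity]\label{thm:infinity}
A complete Ricci-flat $5$-manifold with Euclidean volume growth has a unique tangent cone at infinity.
\end{theorem}

\begin{remark}
For cones that split, \cite{HO} only asks for $|\Ric|=o(r^{-2})$ at infinity. For general cones this is too weak. Let $h_t$, $t\in[-1,1]$, be a smooth family of metrics with $\Ric(h_t)=3h_t$ that are not all isometric, such as K\"ahler--Einstein metrics on cubic surfaces. The end $dr^2+r^2h_{\sin\log\log r}$ has $|\Ric|=O(r^{-2}/\log r)$, and the cone over each $h_t$ is one of its blow-downs.
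\end{remark}

The same argument gives an effective statement for smooth manifolds. Let $\cV_x(r)$ be the volume of $B_r(x)$ divided by that of a Euclidean ball of radius $r$.

\begin{theorem}[Effective uniqueness]\label{thm:effective}
For all $v,\eps>0$ there is $\eta>0$ with the following property. Let $(M^5,g)$ be complete, let $x\in M$ and $0<r_0<1$, and assume
\[
|\Ric|\le\eta,\qquad \cV_x(1)\ge v,\qquad |\cV_x(r_0)-\cV_x(1)|\le \eta .
\]
Then there is a single metric cone, with vertex $x^*$, such that $d_{GH}(B_r(x),B_r(x^*))\le \eps r$ for all $r\in[r_0/\eta,\eta]$.
\end{theorem}

\subsubsection{A gradient inequality in dimension four}
The metrics with $\Ric(g)=3g$ on a closed $4$-orbifold are the critical points of
\[
\cE(g)=\int(\Scal_g-6)\,dv_g .
\]
Call a function $\Phi:[0,\infty)\to[0,\infty)$ a \emph{Dini modulus} if it is nondecreasing and
\begin{equation}\label{eq:dini}
\int_0^1\frac{\Phi(t)}{t^2}\,dt<\infty .
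\end{equation}
The usual \L ojasiewicz inequality corresponds to $\Phi(t)=Ct^{1+c}$. Condition \eqref{eq:dini} corresponds to the weaker inequality of Kurdyka \cite{Kur}.

An \emph{Einstein tree} consists of a compact orbifold $(N_o,g_o)$ with $\Ric=3g_o$, with some points removed, and of trees of Ricci-flat ALE orbifolds attached at these points. Gluing the pieces along necks of logarithmic lengths $L=(L_v)$ gives a closed orbifold $(M_L,g_L)$, with a function $r$ measuring the local scale. Precise definitions of these objects, and of the weighted norms below, are in Section \ref{sec:trees}.

\begin{theorem}[Gradient inequality]\label{thm:gradient}
For every Einstein tree there are $\eta>0$ and a Dini modulus $\Phi$ with the following property. If all $L_v\ge1/\eta$ and $g$ is a metric on $M_L$ with $\|g-g_L\|_{2,\fm}\le\eta$, then
\[
\big|\cE(g)-6\Vol(N_o,g_o)\big|\le\Phi(\delta),\qquad\text{where }\ \delta=\|\Ric(g)-3g\|_{0,\,r^{-2-7/4}} .
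\]
\end{theorem}

\begin{remark}
No integrability, stability or K\"ahler assumption is made. Two features go beyond the inequality of \cite{OAI}, and both are needed in dimension $5$. The bound $o(\delta)$ is improved to the summable rate \eqref{eq:dini}. The norm is also much weaker: it only asks for $r^2|\Ric-3g|\lesssim\delta r^{-7/4}$, so it allows errors of order one at the scale $\delta^{4/7}$.
\end{remark}

\begin{remark}
Besides standard results, we use one theorem from the preprint \cite{OAI} without reproving it, namely path selection. It is stated as Theorem \ref{thm:path}. The isolation theorems of \cite{HO} are not used.
\end{remark}

\subsection{Questions}
The proof gives no explicit rate of convergence, and it uses the dimension in an essential way.

\begin{question}
Can one take $\Phi(t)=Ct^{1+c}$ in Theorem \ref{thm:gradient}?
\end{question}

\begin{question}
Does Theorem \ref{thm:local} hold in dimensions $n\ge6$, at least at the points where one tangent cone splits off $\RR^{n-5}$?
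\end{question}

\subsection{Strategy and organization}
Part 1 proves Theorem \ref{thm:gradient}, and Part 2 applies it in dimension $5$.

\subsubsection{The gradient inequality}
\

\noindent\textbf{Functions of the neck lengths.} Section \ref{sec:dulac} treats functions which have expansions in the monomials $L^ke^{-nL}$ and extend to large complex domains. Path selection gives a finiteness property for their zeros. We apply it to the curves on which the gradient is smallest in each level set, as in \cite{Kur,DK}, and obtain a finite-dimensional gradient inequality.

\noindent\textbf{Reduction to finite dimensions.} Section \ref{sec:gradient} constructs a family of metrics that are Einstein modulo obstructions, in the spirit of \cite{Biq,Oz}. On this family $\cE$ is a function of the above type. The idea of continuing such a family to complex neck lengths in order to apply path selection comes from \cite{OAI}. The version needed here is proved in the appendix, one neck at a time.

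\subsubsection{Uniqueness of tangent cones}
\

\noindent\textbf{A monotone quantity.} Following \cite{Col12,CM}, Section \ref{sec:green} studies the level sets of a Green function. It introduces a quantity $\Theta$ whose change over one scale is about $\delta^2$, where $\delta$ measures in $L^2$ how far the manifold is from a cone.

\noindent\textbf{Cutting off small bubbles.} In dimension $5$, this $L^2$ bound makes the level sets Einstein up to an error of roughly $\delta r^{-3/2}$ at scale $r$. In Section \ref{sec:slices} we discard the regions where this error is not small. Because $3/2<2$, doing so costs only a superlinear power of $\delta$. What remains is close to an Einstein tree, and Theorem \ref{thm:gradient} becomes an inequality for $\Theta$.

\noindent\textbf{Conclusion.} Section \ref{sec:uniqueness} shows that the sum of the numbers $\delta$ over all scales is small. The gradient flow of the Green function then identifies the cross-sections at different scales.

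\part{A gradient inequality for degenerating Einstein $4$-orbifolds}

\section{Functions of the neck lengths}\label{sec:dulac}

\subsection{Dulac maps}
For $A\ge30$ let
\[
\Omega_A=\{L\in\CC:\ \re L>A,\ |\im L|<e^{\re L/A}\}.
\]
The following class is modeled on the transition maps of planar saddles \cite{Ily}.

\begin{definition}
Let $U$ be a ball in a complex Banach space. A bounded holomorphic map $f$ from $\Omega_A^m\times U$ to a Banach space is a \emph{Dulac map} if the following holds for each $j$. There are bounded holomorphic maps $f_{nk}$ of the variables other than $L_j$, indexed by integers $n\ge0$ and $0\le k\le k_n$, such that for every $N$
\[
R_N:=f-\sum_{n\le N}\sum_kf_{nk}L_j^ke^{-nL_j}=o(e^{-NL_j})
\]
as $L_j\to+\infty$ along the \emph{real} axis, uniformly in the other variables. A scalar Dulac map is \emph{real} if it is real for real arguments.
\end{definition}

Since $f$ is bounded, we can take $k_0=0$. We regard $f_{00}$ as the value of $f$ at $L_j=\infty$. To \emph{shrink the domain} means to increase $A$ and decrease $U$.

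\begin{lemma}\label{lem:dulac}
\begin{enumerate}
\item For a Dulac map, $|R_N|\le C_N|L_j|^{C_N}e^{-(N+1/2)\re L_j}$ on the whole domain.
\item A bounded holomorphic map $f$ is Dulac if and only if for all $j$ and $N$ there is a monic polynomial $q$, whose roots are nonpositive integers, such that $q(\partial_{L_j})f=O(e^{-NL_j})$ for real $L_j\ge A+1$, uniformly in the other variables.
\item The coefficients $f_{nk}$ of a Dulac map are Dulac maps on $\Omega_A^{m-1}\times U$.
\item Up to shrinking domains, Dulac maps are stable under sums, products, differentiation and the operators $L_j^2\partial_{L_j}$. If $H$ and $f$ are Dulac and $f$ takes values in a strictly smaller ball than the one on which $H$ is defined, then $H(L,f)$ is Dulac.
\item Let $\Psi(L,z,u)$ be Dulac, with $\Psi(\infty,0,0)=0$ and $\partial_u\Psi(\infty,0,0)$ invertible. Then on a smaller domain the equation $\Psi=0$ has a unique small solution $u(L,z)$, and $u$ is Dulac.
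\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $R_N$ grows at most polynomially in $L_j$, and it is $O(e^{-(N+1/2)L_j})$ on the real axis. On the curved part of $\partial\Omega_A$ we have $e^{\re L_j}\le|L_j|^A$. So for large $C$ the map $R_Ne^{(N+1/2)L_j}L_j^{-C}$ is bounded at $\partial\Omega_A$ and on the real axis. It has exponential type, and each half of $\Omega_A$ lies in a quadrant. By the Phragm\'en--Lindel\"of principle it is bounded.

(2) For a Dulac map take $q(X)=\prod_{n\le N}(X+n)^{k_n+1}$, and use (1) and the Cauchy estimates. Conversely, invert the factors $\partial_{L_j}+n$ of $q(\partial_{L_j})$ in turn, integrating from $+\infty$ if $n<N$ and from $A+1$ otherwise. This writes $f$ as an exponential polynomial with bounded holomorphic coefficients, plus $O(e^{-(N-1)L_j})$. These approximations are compatible, by uniqueness of asymptotic expansions.

(3) Consider the expansion in $L_1$, and fix $n$. Given $M$, choose $q$ with $q(\partial_{L_2})f=O(e^{-ML_2})$. By (1) and the Cauchy estimates in $L_2$, for large real $L_1,L_2$,
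\[
\Big|\sum_{n'\le n}\sum_kq(\partial_{L_2})f_{n'k}\,L_1^ke^{-n'L_1}\Big|\le C\big(e^{-ML_2}+e^{-(n+1/2)L_1}\big).
\]
Restrict to $L_1\in[T,T+1]$. Linear independence of the monomials gives
\[
|q(\partial_{L_2})f_{nk}|\le CT^Ce^{nT}\big(e^{-ML_2}+e^{-(n+1/2)T}\big).
\]
For $T=ML_2/(n+1)$ this is $O(e^{-ML_2/(3n+3)})$. Since $M$ is arbitrary, (2) applies.

(4) This follows from (1), the Cauchy estimates and Taylor's formula.

(5) By (1), $\Psi$ is uniformly close to $\Psi(\infty,\cdot,\cdot)$ on $\Omega_A^m$ once $A$ is large. The contraction principle therefore gives a bounded holomorphic solution $u$. Fix $j$ and $N$. Truncate the expansion of $\Psi$ in $L_j$ at order $N$, and treat the monomials $L_j^ke^{-nL_j}$ with $n\ge1$ as independent small variables. The same contraction solves the truncated equation. Its solution is bounded and holomorphic in these new variables and in the remaining old ones, on the same domain for the latter. It differs from $u$ by $o(e^{-NL_j})$ for real $L_j\to\infty$. Taylor's formula in the new variables gives the expansion of $u$.
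\end{proof}

\subsection{Path selection and finiteness}
We recall the result of \cite[Section 3.1]{OAI}. A \emph{quadratic region} is a set $\{\re L>A,\ |\im L|<c(\re L)^2\}$. Consider finitely many holomorphic functions of $(L_1,\dots,L_m,z)$ that are real for real arguments, where $z\in\CC^d$ is near a real point $z_0$. They are \emph{admissible} if they, and all the coefficients extracted from them recursively in (ii), satisfy the following conditions locally uniformly in $z$.
\begin{enumerate}
\item[(i)] They are bounded on a product of quadratic regions.
\item[(ii)] In each $L_j$ they have an expansion $\sum_{n\in D}\sum_{k\le k_n}f_{nk}L_j^ke^{-nL_j}$, with $D\subset[0,\infty)$ locally finite and $k_0=0$. Truncation at $n\le N$ leaves a remainder $O(e^{-(N+\epsilon_N)\re L_j})$, with $\epsilon_N>0$, on possibly smaller quadratic regions.
\item[(iii)] The coefficients of all orders are holomorphic on one common product of half-strips $\{\re L>A',\ |\im L|<c'\}$ and a neighborhood of $z_0$.
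\item[(iv)] If some of the lengths satisfy $\re L_j=c_jT+o(T)$ with $c_j>0$, the iterated expansion in these lengths can be grouped by the weights $\sum c_jn_j$, and each truncation leaves a remainder of strictly better exponential order in $T$. It suffices to obtain this from successive expansions in single lengths.
\end{enumerate}

\begin{theorem}[Path selection, \cite{OAI}]\label{thm:path}
Suppose that a finite Boolean combination of sign conditions on an admissible family holds along a real sequence with all $L_j\to+\infty$ and $z\to z_0$. Then it holds along a real analytic path $t\mapsto(L(t),z(t))$, defined for large $t$, with the same limits.
\end{theorem}

The domain $\Omega_A$ contains a quadratic region, on which $|L|^C=O(e^{\epsilon\re L})$ for all $C,\epsilon>0$. Hence real Dulac functions are admissible, by Lemma \ref{lem:dulac}(1) and (3).

Consider a compact box $K=[A_0,+\infty]^m\times[-\eps_0,\eps_0]^d$, with interior $\mathring K=(A_0,\infty)^m\times(-\eps_0,\eps_0)^d$. Let $\cR(K)$ be the ring of functions which, near each point of $K$, are real Dulac functions of the lengths that are infinite at that point, with all other variables as parameters. Its elements are continuous on $K$. By Lemma \ref{lem:dulac}, it is stable under $\partial_z$, $\partial_{L_j}$ and $L_j^2\partial_{L_j}$, and restriction to a face gives an element of the ring of that face.

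\begin{lemma}\label{lem:finite}
Let $y\in\RR^k$ be additional variables.
\begin{enumerate}
\item A system of $m+d+k$ equations from $\cR(K)[y]$ has finitely many nondegenerate solutions in $\mathring K\times\RR^k$.
\item Let $f_1,\dots,f_l,h\in\cR(K)[y]$ and $Z=\{f_1=\dots=f_l=0,\ h\ne0\}\subset\mathring K\times\RR^k$. If the $df_j$ are independent along $Z$, then $Z$ has finitely many connected components.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise take a sequence of distinct nondegenerate solutions which converges in $K\times[-\infty,\infty]^k$. Replace each divergent $y_j$ by $y_j'=1/y_j$, and clear denominators in the equations and in their Jacobian determinant. Being a nondegenerate solution with all $y'_j\ne0$ is now a finite set of sign conditions on real Dulac functions. If some length diverges, Theorem \ref{thm:path} gives a nonconstant path of nondegenerate solutions. If none does, the classical curve selection lemma for semianalytic sets gives one. This is absurd, because nondegenerate solutions are isolated.

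(2) Use the coordinates $(e^{-L},z,y)$. Multiply $h$ by a polynomial in $(e^{-L},z)$ that vanishes on $K\setminus\mathring K$ and nowhere in $\mathring K$. Adding a variable $y_0$ and the equation $y_0h=1$ turns $Z$ into a closed submanifold of a Euclidean space. The squared distance to a generic point is a proper Morse function on it, so it has a critical point on each component. The critical points correspond to nondegenerate solutions of the Lagrange multiplier system, and (1) applies.
\end{proof}

\subsection{The finite-dimensional inequality}
We use the Euclidean gradient in the coordinates $x=(1/L_1,\dots,1/L_m,z)$, so that $|\nabla F|^2=|\partial_zF|^2+\sum_jL_j^4|\partial_{L_j}F|^2$.

\begin{proposition}\label{prop:KL}
Let $F$ be a real Dulac function on $\Omega_A^m\times U$, with $0\in U\subset\CC^d$. There is a Dini modulus $\Phi$ such that $|F-F(\infty,0)|\le\Phi(|\nabla F|)$ at all real points close enough to $(\infty,0)$.
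\end{proposition}

\begin{proof}
We may assume that $F(\infty,0)=0$ and that $F$ is not constant. Choose a box $K$ in the domain. Then $F$ and $J=|\nabla F|^2$ belong to $\cR(K)$.

\emph{Step 1: finitely many arcs.} Let $a\in\RR^{m+d}$, and let $\sigma$ be an open face of $K$ of positive dimension, possibly $\mathring K$. Write $a_\sigma$ and $\nabla_\sigma$ for the components tangent to $\sigma$, and set
\[
Z_\sigma=\{(x,\lambda)\in\sigma\times\RR:\ J\ne0,\ \lambda\nabla_\sigma F-\nabla_\sigma\log J=a_\sigma\}.
\]
By Sard's theorem we can fix $a$ so that each $Z_\sigma$ is a regular level set, hence an analytic curve. After multiplication by $J$ its equations lie in $\cR(\bar\sigma)[\lambda]$. Their maximal minors give a nowhere vanishing tangent vector field $T$ with coefficients in this ring.

Let $\varphi$ be $F$, $J$ or a coordinate $x_j$. By Lemma \ref{lem:finite}, both $Z_\sigma$ and $Z_\sigma\cap\{T\varphi\ne0\}$ have finitely many components. So on each component of $Z_\sigma$ the analytic function $T\varphi$ vanishes identically or has finitely many zeros. It follows that $\bigsqcup_\sigma Z_\sigma$ is a finite union of points and open arcs, on each of which $F$, $J$ and all $x_j$ are constant or strictly monotone. In particular the projections of the arcs to $K$ have finite total length $\ell$.

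Put $C_0^2=\max_Ke^{a\cdot x}/\min_Ke^{a\cdot x}$ and
\[
\Phi_0(t)=\sum_{\text{arcs}}\int_{\{|\nabla F|\le C_0t\}}|dF| .
\]
This function is nondecreasing and right continuous. It is a Dini modulus, since by Fubini's theorem
\[
\int_0^\infty\frac{\Phi_0(t)}{t^2}\,dt=C_0\sum_{\text{arcs}}\int\frac{|dF|}{|\nabla F|}\le C_0\ell .
\]

\emph{Step 2: the inequality.} Choose $s_0>0$ smaller than every nonzero value of $|F|$ at the vertices of $K$, at the finitely many points above, and at the ends of the arcs. Let $x\in K$ be such that $s=F(x)\in(0,s_0/2)$ is a regular value of every $F|_\sigma$. Let $x'$ minimize $e^{a\cdot x}J$ on $K\cap\{F=s\}$. Then $|\nabla F|(x')\le C_0|\nabla F|(x)$. By the Lagrange multiplier rule $x'$ lies on one of the arcs, and $F$ takes all values in $(0,s_0)$ on this arc.

If $J$ is a nondecreasing function of $F$ on the arc, then $|\nabla F|\le|\nabla F|(x')$ on its part $\{0<F<s\}$. Hence $s\le\Phi_0(|\nabla F|(x))$. Otherwise $J(x')$ is at least the value of $J$ at the point of the arc where $F=s_0/2$, and so $|\nabla F|(x)$ is bounded below by a fixed positive constant. In both cases $F(x)\le\Phi(|\nabla F|(x))$, where $\Phi(t)=\Phi_0(t)+Ct^2$.

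By Sard's theorem, and because $F$ is not constant on any open set, the points $x$ considered are dense in $\{0<F<s_0/2\}$. Since $\Phi$ is upper semicontinuous, the inequality holds on all of this set. Negative values of $F$ are treated in the same way.
\end{proof}

\section{The gradient inequality on Einstein trees}\label{sec:gradient}

From now on we fix
\[
p=32,\qquad\gamma=\tfrac74,\qquad\alpha\in(0,1).
\]
The letter $\Gamma$ denotes a finite subgroup of $O(4)$ acting freely on $\Sp^3$. Tensors on $\RR^4/\Gamma$ are identified with their Cartesian components on $\RR^4$, and $\Id$ is the Euclidean metric.

\subsection{Einstein trees and weighted norms}\label{sec:trees}

\begin{definition}
An \emph{Einstein tree} consists of a finite tree with root $o$, a number $c_0\in(0,1)$, a group $\Gamma_v$ for each vertex $v\ne o$, and a Riemannian $4$-orbifold $(N_v,g_v)$ with isolated singularities for each vertex $v$, such that:
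\begin{enumerate}
\item $\Ric(g_o)=3g_o$, and $\Ric(g_v)=0$ for $v\ne o$;
\item outside a compact set, $N_v$ is the disjoint union of a \emph{puncture} $\{0<|x|<c_0\}/\Gamma_{v'}$ for each child $v'$ of $v$ and, if $v\ne o$, of a region $\{|x|>1/c_0\}/\Gamma_v$;
\item the coordinates on these ends are harmonic, and for every $k$ the quantity $|x|^k|\partial^k(g_v-\Id)|$ is $O(|x|^{1/2})$ at the punctures and $O(|x|^{-1/2})$ at infinity.
\end{enumerate}
\end{definition}

Let $L=(L_v)_{v\ne o}$ be large numbers. Put $\eps_o=1$, and $\eps_{v'}=e^{-L_{v'}}\eps_v$ when $v'$ is a child of $v$. Write $x_v$ for the coordinate on the puncture of $N_v$ belonging to $v'$, and $x_{v'}$ for the coordinate at infinity of $N_{v'}$. Truncate these two ends and identify them by $x_v=e^{-L_{v'}}x_{v'}$ along the \emph{neck} $\{|x_v|<c_0,\ |x_{v'}|>1/c_0\}$. Doing this for every edge gives a closed orbifold $M_L$. Set
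\[
g_L=\sum_v\chi_v\,\eps_v^2g_v,
\]
where $(\chi_v)$ is a partition of unity with fixed profile which varies only on the annuli $1\le e^{L_{v'}/2}|x_v|\le2$.

Extend $|x|$ from the ends to a smooth positive function $r_v$ on $N_v$. The functions $\eps_vr_v$ define a function $r$ on $M_L$, and
\begin{equation}\label{eq:vol}
\Vol\{r\le t\}\le Ct^4 .
\end{equation}
Here and below, constants may depend on the tree but not on $L$. Let $\fm=|x_v|^{1/4}+|x_{v'}|^{-1/4}$ on the necks, and $\fm=1$ elsewhere. For a tensor $T$ and a weight $\mu>0$ define, with respect to $g_L$ and with a small fixed $c_1$,
\[
|T|_k(y)=\sum_{j\le k}r(y)^j\Big(\fint_{B(y,c_1r(y))}|\nabla^jT|^p\Big)^{1/p},\qquad\|T\|_{k,\mu}=\sup\mu^{-1}|T|_k .
\]
The corresponding spaces are denoted $W^k_\mu$, and we use the same notation on $N_v$. Metrics on $M_L$ are only required to be of class $W^{2,p}$.

We use the standard theory of elliptic operators on conical ends \cite{LM,Bar}. The Euclidean Laplacian on $\RR^4\setminus\{0\}$ is an isomorphism $W^{k+2}_{|x|^b}\to W^k_{|x|^{b-2}}$ if $b\notin\mathbb Z$. Consider a second order elliptic operator on $N_v$ which is asymptotic on the ends to a multiple of the componentwise Laplacian, and a weight $\mu$ which is a noninteger power of $|x|$ on each end. Such an operator has a right inverse far out on each end. It is Fredholm $W^{k+2}_\mu\to W^k_{\mu/r^2}$, and its range has a complement made of smooth compactly supported sections.

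\subsection{Gauge fixing}
Let $\bar\nabla$ be a torsion-free connection on $N_v$ which is the Levi-Civita connection of $g_v$ off the ends, the Euclidean connection far out on the ends, and a convex combination of the two in between. For large $L$ these connections glue to one on $M_L$. The DeTurck vector field of a metric $g$ is
\[
W(g)=g^{ab}(\nabla^g-\bar\nabla)_{ab}.
\]
Since the coordinates on the ends are harmonic, $W(g_v)=0$.

\begin{lemma}\label{lem:gauge}
There are finite-dimensional spaces $\bK_v$ of smooth compactly supported vector fields on $N_v$ with the following property. Identify $\xi=(\xi_v)\in\bK=\bigoplus\bK_v$ with the vector field $\sum\eps_v^{-2}\xi_v$ on $M_L$. For every $\eta'>0$ there is $\eta>0$ such that, if all $L_v\ge1/\eta$ and $\|g-g_L\|_{2,\fm}\le\eta$, then some $W^{3,p}$ diffeomorphism $\phi$ of $M_L$ satisfies
\[
W(\phi_*g)=\xi\in\bK,\qquad|\xi|+\|\phi_*g-g_L\|_{2,\fm}\le\eta',\qquad \tfrac12r\le r\circ\phi\le2r .
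\]
\end{lemma}

\begin{proof}
Let $\tau(g,\phi)$ be the tension field of $\phi:(M_L,g)\to(M_L,\bar\nabla)$. It equals $-W(\phi_*g)\circ\phi$. We look for $\phi=\overline{\exp}\,X$ solving $\tau(g,\phi)+\xi\circ\phi=0$. After parallel transport back to the base point, the left side is a map
\[
(g-g_L,X,\xi)\in W^2_{\fm}\times W^3_{r\fm}\times\bK\longrightarrow W^1_{\fm/r}.
\]
Near the origin it is bounded in $C^2$ uniformly in $L$, because $\fm$ is bounded, $p>4$, and $g$ is not composed with $\phi$. Its value at the origin is $-W(g_L)$. This is supported in the middles of the necks and has norm $O(\sum e^{-L_v/8})$. By the implicit function theorem, it suffices to find a uniformly bounded right inverse of the linearization $(X,\xi)\mapsto\mathcal DX+\xi$.

The corresponding operator $\mathcal D_v$ on $N_v$ is the componentwise Laplacian of $g_v$ far out on the ends. It is Fredholm for the weight equal to $|x|^{5/4}$ at the punctures and $|x|^{3/4}$ at infinity. Let $\bK_v$ be a complement of its range. Given $f$, solve $\mathcal D_vX_v+\xi_v=\chi_vf$ on each rescaled $N_v$ with a bounded right inverse. Cut $X_v$ off three quarters of the way along each adjacent neck, and sum over $v$.

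At such a cut-off, on a neck of length $L$, the weight of $N_v$ is smaller than that of $M_L$ by a factor $O(e^{-L/8})$. On the support of the truncated $X_v$, the coefficients of $\mathcal D$ and $\mathcal D_v$ differ by $O(e^{-L/8})$. We have thus built a bounded right inverse up to an error whose norm tends to $0$. A Neumann series removes the error.
\end{proof}

\subsection{Obstructions and a uniform estimate}
For $\xi\in\bK$ define the gauged Einstein operator
\[
\bG(g,\xi)=\Ric(g)-3g-\tfrac12\mathcal L_{W(g)-\xi}\,g .
\]
On $N_v$, with $g=\eps_v^2u$, it equals $\Ric(u)-3\eps_v^2u-\frac12\mathcal L_{W(u)-\xi_v}u$. Let $P_v$ be the linearization of this expression at $u=g_v$, for $\xi_v=0$ and $L=\infty$. At $L=\infty$ we have $\eps_o=1$ and $\eps_v=0$ for $v\ne o$.

The operator $P_v$ differs from $\frac12\nabla^*\nabla$ by lower order terms that decay on the ends. The latter is formally self-adjoint and has no indicial root in $(-2,0)$. So $P_v:W^2_{r^{-\gamma}}\to W^0_{r^{-2-\gamma}}$ is Fredholm of index zero. Choose a complement $\bO_v$ of its range, made of smooth compactly supported tensors. Choose also a linear map $\pi_v$ to $\RR^{\dim\bO_v}$, given by integration against such tensors, which is injective on $\ker P_v$. Then
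\begin{equation}\label{eq:inj}
k\in W^2_{r^{-\gamma}}(N_v),\quad P_vk\in\bO_v,\quad\pi_vk=0\qquad\Longrightarrow\qquad k=0 .
\end{equation}
We regard $\bO=\bigoplus\bO_v$ as a space of tensors on $M_L$.

\begin{lemma}\label{lem:uniform}
There are $\eta_1,C>0$ with the following property. Assume that all $L_v\ge1/\eta_1$, that $|\xi|\le\eta_1$, that $\|g_j-g_L\|_{2,1}\le\eta_1$ for $j=1,2$, and that $\pi_v(g_1-g_2)=0$ for all $v$. Then for every $\bo\in\bO$,
\[
\|g_1-g_2\|_{2,r^{-\gamma}}\le C\|\bG(g_1,\xi)-\bG(g_2,\xi)-\bo\|_{0,r^{-2-\gamma}} .
\]
\end{lemma}

\begin{proof}
Let $P_L$ be the linearization of $\bG(\cdot,0)$ at $g_L$. On the segment from $g_1$ to $g_2$, the linearization of $\bG(\cdot,\xi)$ differs from $P_L$ by $O(\eta_1)$ in operator norm. So it suffices to prove the estimate for $P_L$.

If it fails, there are $L^i\to\infty$, tensors $k_i$ with $\pi_vk_i=0$ and $\|k_i\|_{2,r^{-\gamma}}=1$, and $\bo_i\in\bO$, such that $P_{L^i}k_i-\bo_i\to0$ in $W^0_{r^{-2-\gamma}}$. The $\bo_i$ are then bounded in that space. Choose $y_i$ with $r^\gamma|k_i|_2(y_i)\ge\frac12$. Rescale the metric so that $r(y_i)=1$, and normalize $k_i$ accordingly. A subsequence of the rescaled spaces converges either to some $N_v$, up to scale, or to a flat cone without its vertex. The $\bo_i$ subconverge, since the spaces $\bO_v$ have finite dimension. By interior estimates the $k_i$ subconverge strongly in $W^{2,p}_{\rm loc}$ to some $k\ne0$ with $|k|_2\le Cr^{-\gamma}$.

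On $N_v$ this contradicts \eqref{eq:inj}. On a cone the components of $k$ are harmonic functions on $\RR^4\setminus\{0\}$ bounded by $C|x|^{-7/4}$, so they vanish.
\end{proof}

\subsection{The Einstein modulo obstructions family}
Far out on the ends, the equation $\bG=0$ takes the form
\begin{equation}\label{eq:neck}
-\tfrac12g^{ab}\partial_a\partial_bg+Q(g,\partial g)=\lambda g .
\end{equation}
Here $Q$ is quadratic in $\partial g$, with coefficients polynomial in $g$ and $g^{-1}$, and $\lambda$ is the Einstein constant at the chosen scale. The next proposition is proved in Appendix \ref{app:neck}. Its data are triples
\[
y=(\phi_+,\phi_-,\lambda)\in C^{5,\alpha}(\Sp^3,\operatorname{Sym}^2\CC^4)^2\times\CC .
\]

\begin{proposition}\label{prop:neck}
There are $A,C,c>0$ and a ball $U$ about $y=0$ with the following properties. For real $L>A$ and real $y\in U$, equation \eqref{eq:neck} has a solution $g$ on $\{e^{-L}\le|x|\le1\}$ which equals $\Id+\phi_+$ on the outer sphere and $\Id+\phi_-$ on the inner sphere. It depends $O(4)$-equivariantly on $y$, and smoothly on $(L,y)$ in the interior.
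\begin{enumerate}
\item We have $\sum_{k\le2}|x|^k|\partial^k(g-\Id)|\le C|y|$ and $|\partial_yg|+|\partial_Lg|\le C$. Where $|x|\ge e^{-L/4}$, we have $|\partial_Lg|\le Ce^{-cL}$.
\item The restrictions $D_+=g|_{|x|=e^{-1}}$ and $D_-=g|_{|x|=e^{1-L}}$ extend to Dulac maps from $\Omega_A\times U$ to $C^{k,\alpha}(\Sp^3)$, for every $k$. The integral $\mathcal I$ of $(\Scal_g-2\lambda)\,dv_g$ between these two spheres extends to a Dulac function.
\item At $L=\infty$ we have $D_\pm=g_\pm|_{|x|=e^{\mp1}}$. Here $g_+$ solves \eqref{eq:neck} on $\{0<|x|\le1\}$, $g_-$ solves it with $\lambda=0$ on $\{|x|\ge1\}$, and $g_\pm=\Id+\phi_\pm$ on the unit sphere. The solution $g_+$ does not depend on $\phi_-$. Moreover $\partial_{\phi_+}g_+$ is bounded and $\partial_{\phi_-}g_-=O(|x|^{-1/2})$.
\item Let $g_\pm$ be any solutions of the two equations in \emph{(3)}. If $|\lambda|$ and $\sup|x|^{k\mp1/2}|\partial^k(g_\pm-\Id)|$, $k\le6$, are small enough, then they are the solutions attached in \emph{(3)} to their own boundary values.
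\end{enumerate}
\end{proposition}

The parameters of our family are $L$ and $z=((z_v),\xi)$, where $z_v\in\RR^{\dim\bO_v}$ and $\xi\in\bK$.

\begin{proposition}\label{prop:family}
For $(L,z)$ close to $(\infty,0)$ there is a metric $\hat g=\hat g(L,z)$ on $M_L$ with
\[
\bG(\hat g,\xi)\in\bO,\qquad\pi_v(\eps_v^{-2}\hat g-g_v)=z_v,\qquad\|\hat g-g_L\|_{2,1}\le\eta_1 .
\]
The function $F(L,z)=\cE(\hat g)$ is a real Dulac function with $F(\infty,0)=6\Vol(N_o,g_o)$, and
\begin{equation}\label{eq:gradF}
|\nabla F|\le C\|\Ric(\hat g)-3\hat g\|_{0,r^{-2-\gamma}} .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: an equation in fixed Banach spaces.} Fix a small $r_0$. We require that on the parts $|x|\le r_0$ and $|x|\ge1/r_0$ of the ends, $\bar\nabla$ is Euclidean and the sections defining $\bK_v$, $\bO_v$ and $\pi_v$ vanish. For an edge from $v$ to its child $v'$, the coordinate $x=x_v/r_0$ identifies $\{|x_v|\le r_0,\ |x_{v'}|\ge1/r_0\}$ with the annulus of Proposition \ref{prop:neck}, of length $L_{v'}+2\log r_0$. Let $K_v$ be the compact orbifold with boundary obtained from $N_v$ by removing the parts $|x|<r_0/e$ and $|x|>e/r_0$ of its ends. It overlaps each adjacent annulus in a region of logarithmic length $1$.

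The unknowns are $u_v=g_v+h_v\in C^{5,\alpha}(K_v)$ and $\bo_v\in\bO_v$. They determine, for each edge, the data
\[
y_{v'}=\big(u_v|_{|x_v|=r_0}-\Id,\ \ u_{v'}|_{|x_{v'}|=1/r_0}-\Id,\ \ 3\eps_v^2r_0^2\big).
\]
We impose
\[
\bG(\eps_v^2u_v,\xi)=\bo_v\ \text{ on }K_v,\qquad\pi_vh_v=z_v,
\]
and on each component of $\partial K_v$ we require $u_v$ to equal the corresponding $D_\pm(L_{v'}+2\log r_0,y_{v'})$. After complexification this is an equation $\Psi(L,z,h,\bo)=0$ with $\Psi$ Dulac. If $r_0$ is small, Proposition \ref{prop:neck}(4) gives $\Psi(\infty,0,0,0)=0$.

\emph{Step 2: the linearization is invertible.} At $L=\infty$, the equations for a vertex involve only its own unknowns and those of its parent. The linearization in $(h,\bo)$ is therefore block triangular. Each diagonal block has index zero. Indeed the Dirichlet problem for $P_v$ on $K_v$ has index zero, the target of $\pi_v$ has the dimension of $\bO_v$, and the derivatives of $D_\pm$ are compact operators by Proposition \ref{prop:neck}(2).

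Let $(k,\bo)$ be in the kernel of the block of $v$. On each overlap, $k$ and the associated variation of $g_\pm$ solve $P_v(\cdot)=0$, and they agree on both boundary spheres. They coincide, because $P_v$ is close to $-\frac12\Delta$ there when $r_0$ is small. So $k$ extends to a solution of $P_vk=\bo$ on $N_v$ which is bounded at the punctures and $O(|x|^{-1/2})$ at infinity. Since there is no indicial root in $(-2,0)$, it is $O(|x|^{-\gamma})$ at infinity. Now \eqref{eq:inj} gives $k=0$ and $\bo=0$.

\emph{Step 3: the metric.} Lemma \ref{lem:dulac}(5) gives a Dulac solution $(h,\bo)(L,z)$, which is real for real parameters by uniqueness. On each overlap, $u_v$ and the solution of Proposition \ref{prop:neck} solve the same Dirichlet problem for \eqref{eq:neck} and are $C^2$-close to $\Id$, so they agree. The pieces thus define a metric $\hat g$ on $M_L$.

By Proposition \ref{prop:neck}(1), $\|\hat g-g_L\|_{2,1}\le Cr_0^{1/2}+o(1)$ as $(L,z)\to(\infty,0)$, with $C$ independent of $r_0$. Since $\eta_1$ does not depend on $r_0$, we may assume that this is at most $\eta_1$. Finally,
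\[
F=\sum_v\eps_v^2\int_{K_v}(\Scal_{u_v}-6\eps_v^2)\,dv_{u_v}+\sum_{\text{edges }v\to v'}\eps_v^2r_0^2\,\mathcal I(L_{v'}+2\log r_0,y_{v'})
\]
is Dulac. As $(L,z)\to(\infty,0)$, the metric $\hat g$ converges locally to $g_o$ on $N_o$, while $\{r\le t\}$ contributes $O(t^2)$ to $\cE$ by \eqref{eq:vol}. Hence $F(\infty,0)=6\Vol(N_o,g_o)$.

\emph{Step 4: the gradient.} With $T=\Ric(g)-3g$, the first variation of $\cE$ is
\begin{equation}\label{eq:firstvar}
d\cE_g(k)=-\int\big\langle T-\tfrac12(\operatorname{tr}T)g,\,k\big\rangle\,dv_g .
\end{equation}
Let $\hat\delta$ be the norm on the right of \eqref{eq:gradF}. For $g=\hat g$, \eqref{eq:vol} gives $\int_{\{r\le t\}}|T|\le C\hat\delta\,t^{1/4}$. The variations $\partial_z\hat g$ are bounded with respect to $g_L$, by the Cauchy estimates and Proposition \ref{prop:neck}(1). So $|\partial_zF|\le C\hat\delta$.

To differentiate in $L_v$, identify the orbifolds $M_L$ by stretching an annulus of bounded length in the middle of the neck that leads to $v$. We have $\partial_{L_v}h=O(e^{-cL_v})$ by Lemma \ref{lem:dulac}(1). Together with Proposition \ref{prop:neck}(1), this shows that the variation of $\hat g$ is bounded everywhere, and is $O(e^{-cL_v})$ outside $\{r\le Ce^{-L_v/4}\}$. Hence $|\partial_{L_v}F|\le C\hat\delta e^{-c'L_v}$ for some $c'>0$, and \eqref{eq:gradF} follows.
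\end{proof}

\subsection{Proof of the gradient inequality}

\begin{proof}[Proof of Theorem \ref{thm:gradient}]
By Lemma \ref{lem:gauge} we may assume that $W(g)=\xi\in\bK$. This changes $\delta$ by at most a bounded factor. Then $\bG(g,\xi)=\Ric(g)-3g$. Put $z_v=\pi_v(\eps_v^{-2}g-g_v)$. If $\eta$ is small, then $(L,z)$ is close to $(\infty,0)$ and $\hat g=\hat g(L,z)$ is defined. Lemma \ref{lem:uniform} gives $\|g-\hat g\|_{2,r^{-\gamma}}\le C\delta$. Consequently every metric $g_t$ on the segment from $g$ to $\hat g$ satisfies
\[
|g-\hat g|+r^2|\Ric(g_t)-3g_t|_0\le C\min(1,\delta r^{-\gamma}).
\]
By \eqref{eq:gradF}, $|\nabla F|(L,z)\le C\delta$. By \eqref{eq:firstvar} and \eqref{eq:vol}, splitting the integral at $r=\delta^{4/7}$,
\[
|\cE(g)-F(L,z)|\le C\int r^{-2}\min(1,\delta r^{-\gamma})^2\le C\delta^{8/7}.
\]
If $\Phi_F$ is the modulus given by Proposition \ref{prop:KL}, the theorem holds with $\Phi(t)=\Phi_F(Ct)+Ct^{8/7}$.
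\end{proof}

In the application, the tree appears only after passing to a subsequence. We therefore need a modulus that does not depend on the tree.

\begin{corollary}\label{cor:universal}
There is a Dini modulus $\Phi_*$, with $\Phi_*(t)\ge t^{8/7}$, such that the following holds for every Einstein tree. Let all $L^i_v\to\infty$, let $\delta_i\to0$ be positive, and let $g_i$ be metrics on $M_{L^i}$ with
\[
\|g_i-g_{L^i}\|_{2,\fm}\to0,\qquad\|\Ric(g_i)-3g_i\|_{0,r^{-2-\gamma}}=O(\delta_i).
\]
Then $\cE(g_i)=6\Vol(N_o,g_o)+O(\Phi_*(\delta_i))$.
\end{corollary}

\begin{proof}
Decreasing $c_0$ or changing the functions $r_v$ only changes the norms by bounded factors, so we may take $c_0$ rational. The smooth data of an Einstein tree (the combinatorial tree, the groups, and the orbifolds with their end charts) then fall into countably many isomorphism classes. For fixed smooth data, measure the distance between two Einstein trees in the spaces $W^2_\mu(N_v)$, with $\mu=|x|^{1/4}$ at the punctures and $\mu=|x|^{-1/4}$ at infinity. This gives a separable space, because the metrics approach $\Id$ at the faster rate $\frac12$. Each tree has a neighborhood whose members satisfy $\|g'_L-g_L\|_{2,\fm}<\eta/2$ for all large $L$, where $\eta$ is given by Theorem \ref{thm:gradient}.

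Countably many such neighborhoods cover all Einstein trees. Let $\Phi_j$ be the moduli of their centers and $V_j$ the volumes of their roots. Set
\[
\Phi_*(t)=t^{8/7}+\sum_{j,k\ge1}c_{jk}\min(1,\Phi_j(kt)),
\]
with $c_{jk}>0$ so small that $\Phi_*$ is a Dini modulus. Given a sequence as in the statement, there are $j$ and $k$ with $|\cE(g_i)-6V_j|\le\Phi_j(k\delta_i)$ for large $i$. Since $\cE(g_i)\to6\Vol(N_o,g_o)$, we have $V_j=\Vol(N_o,g_o)$, and the claim follows.
\end{proof}

\part{Tangent cones of Einstein $5$-manifolds}

Theorems \ref{thm:local}, \ref{thm:infinity} and \ref{thm:effective} will follow from the next statement.

\begin{theorem}\label{thm:seq}
Let $(M_i,g_i,x_i)$ be complete pointed $5$-manifolds with $\sup|\Ric(g_i)|\to0$ and $\Vol(B_1(x_i))\ge v>0$, and let $r_i\in(0,1]$. Assume that $(M_i,g_i,x_i)$ and $(M_i,r_i^{-2}g_i,x_i)$ converge to cones $C(Y)$ and $C(Y')$, pointed at their vertices. If $\Vol(Y)=\Vol(Y')$, then $Y$ and $Y'$ are isometric.
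\end{theorem}

We work under these hypotheses until the theorem is proved. We write $\omega=\Vol(Y)$ and fix numbers $\kappa_i>0$ with $\sup|\Ric(g_i)|\le\kappa_i\to0$. The index $i$ is often omitted, and $a_i\ll b_i$ means $a_i/b_i\to0$.

\section{The Green function and a monotone quantity}\label{sec:green}

\subsection{Preliminaries}\label{sec:prelim}
Let $r_h(y)$ be the supremum of the radii $t$ for which $B_t(y)$ has harmonic coordinates with $|g-\Id|+t|\partial g|\le10^{-3}$. It is a $1$-Lipschitz function. We use the following facts about noncollapsed limits of $5$-manifolds with $|\Ric|\to0$.
\begin{enumerate}
\item[(a)] Volumes of balls converge \cite{Col97}. If the volume ratio at a point of the limit is constant, the limit is a cone with that vertex \cite{CC96}.
\item[(b)] The regular set of the limit is open and Ricci-flat, and the convergence is $C^{1,\alpha}$ on it. A limit of points $y_i$ is regular if and only if $\liminf r_h(y_i)>0$ \cite{And90,CC97}.
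\item[(c)] A limit cone that splits off $\RR^2$ is $\RR^5$ \cite{CN}. Hence a limit cone that splits off a line is $\RR\times\RR^4/\Gamma$, and its volume ratio is $1/|\Gamma|$.
\end{enumerate}
Suppose that $C(N)$ or $\RR\times N$ is a limit. By (b) and (c), the tangent cones of $N$ are of the form $\RR^4/\Gamma$ and its singular points are isolated. In the first case $N$ is a compact connected orbifold with $\Ric=3$, by \cite{JN} and the removable singularity theorem of \cite{BKN}. In the second case, if $N$ has Euclidean volume growth, its tangent cones at infinity are also of the form $\RR^4/\Gamma$, so its singular set is finite.

\subsection{The Green function}
By a \emph{sequence of scales} we mean numbers $s_i\in[r_i/2,1]$. By the Bishop--Gromov inequality and (a), every sublimit of $(M_i,s_i^{-2}g_i,x_i)$ is a cone whose cross-section has volume $\omega$. A bound or a convergence statement that is proved along a subsequence of every sequence of scales holds uniformly in the scale as $i\to\infty$. We use this without comment.

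Choose $R_i\to\infty$ so slowly that $\kappa_iR_i^2\to0$ and $(M_i,R_i^{-2}g_i,x_i)\to C(Y)$. Let $G$ be the Dirichlet Green function, with pole $x_i$, of a smooth domain between $B_{R_i}(x_i)$ and $B_{2R_i}(x_i)$. Normalize it to have total flux $3\omega$. These domains satisfy a uniform Euclidean Sobolev inequality, so $G\le C\,d(x_i,\cdot)^{-3}$ \cite{SC}.

Along a sequence of scales, $s_i^3G$ therefore subconverges to a harmonic function on the limit cone minus its vertex. The limit is bounded by $Cd^{-3}$, where $d$ is the distance to the vertex. By separation of variables it is a multiple of $d^{-3}$. The gradients are locally bounded by the Cheng--Yau estimate, and they converge on the regular set. So the flux passes to the limit, and the limit is exactly $d^{-3}$.

Following \cite{Col12,CM}, set
\[
b=G^{-1/3},\qquad w=|\nabla b|,\qquad B=\nabla^2b^2-2w^2g .
\]
After rescaling by a sequence of scales, $b\to d$ locally uniformly away from the vertex. By the maximum principle, $\{\frac14\le b\le4\}$ then lies in the metric annulus $\{\frac15\le d\le5\}$. On this set $w\le C$, and $w\to1$ locally uniformly on the regular part.

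The equation $\Delta G=0$ reads $\Delta b^2=10w^2$. Thus
\begin{equation}\label{eq:basic}
\operatorname{tr}B=0,\qquad b\nabla w^2=B(\nabla b),\qquad s^{-4}\int_{\{b=s\}}w=\omega
\end{equation}
for regular values $s$. Since $|\nabla b^2|^2=4b^2w^2$, the Bochner formula for $b^2$ becomes
\[
2b^2\Delta w^2-6\langle\nabla b^2,\nabla w^2\rangle=|B|^2+\Ric(\nabla b^2,\nabla b^2).
\]
This is Colding's identity
\begin{equation}\label{eq:colding}
\Delta(Gw^2)=\tfrac12b^{-5}\big(|B|^2+\Ric(\nabla b^2,\nabla b^2)\big).
\end{equation}
With $\nu=\nabla b/w$, the flux of $-\frac13\nabla(Gw^2)$ through $\{b=s\}$ is
\[
\Theta(s)=s^{-4}\int_{\{b=s\}}\big(w^3-\tfrac13wB(\nu,\nu)\big).
\]
By \eqref{eq:colding}, for $t<s$,
\begin{equation}\label{eq:mono}
\Theta(t)-\Theta(s)=\frac16\int_{\{t<b<s\}}b^{-5}\big(|B|^2+\Ric(\nabla b^2,\nabla b^2)\big).
\end{equation}
This formula also extends $\Theta$ to critical values. Finally, define $\delta(s)>0$ by
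\[
\delta(s)^2=\int_{\{s/2\le b\le2s\}}b^{-5}|B|^2+\kappa s^2 .
\]
Both $\Theta$ and $\delta$ are scale invariant.

We have $\delta(s_i)\to0$ for every sequence of scales. To see this, rescale so that $s_i=1$, and test \eqref{eq:colding} against $\chi(b)$ with $\chi\in C_c^\infty(\frac14,4)$. The left side becomes $\int b^{-3}w^4(\chi''+4\chi'/b)$, which tends to $\omega\int t^{-3}(t^4\chi')'\,dt=0$.

\subsection{Estimates at small scales}
Fix a sequence of scales and rescale so that $s_i=1$. Write $\delta=\delta(1)$, so that $|\Ric|\le\delta^2$. Let $\rho=\min(r_h,10^{-2})$ and $\mathcal A=\{\frac34\le b\le\frac32\}$.

\begin{lemma}\label{lem:pointwise}
There are constants $\bar w=\bar w_i\to1$ such that, for $y\in\mathcal A$ and $t\le10^{-2}$,
\begin{gather}
\fint_{B_t(y)}\big(t^2|B|^2+|w^2-\bar w^2|^2\big)\le C\delta^2t^{-3},\label{eq:morrey}\\
\rho|B|+|w^2-\bar w^2|+\rho^2\Big(\fint_{B_{\rho/4}(y)}|\nabla B|^p\Big)^{1/p}\le C\delta\rho^{-3/2}\quad\text{at }y.\label{eq:pointwise}
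\end{gather}
\end{lemma}

\begin{proof}
The bound for $B$ in \eqref{eq:morrey} follows from $\Vol(B_t(y))\ge ct^5$. By \eqref{eq:basic} and the Poincar\'e inequality, the mean square oscillation of $w^2$ on $B_t(y)$ is at most $C\delta^2t^{-3}$. Let $\bar w^2$ be the mean of $w^2$ on one ball of radius $10^{-2}$ centered in $\mathcal A$. Any other such ball is joined to it by a chain of boundedly many overlapping balls, since the limit cross-section is connected. Comparing means along this chain, and then along dyadic concentric balls, gives \eqref{eq:morrey}.

Commute $\Delta$ and $\nabla^2$ in $\Delta b^2=10w^2$, and use \eqref{eq:basic}. This gives
\[
\Delta B=\Rm*B+\nabla\big(b^{-1}B*\nabla b+\Ric*\nabla b^2\big)+w^2\,\Ric*g .
\]
In harmonic coordinates on $B_{\rho/2}(y)$, rescaled to unit size, the metric is bounded in $W^{2,q}$ for every finite $q$. The interior $W^{1,p}$ estimate for this linear equation yields
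\[
\sup_{B_{\rho/4}(y)}|B|+\rho\Big(\fint_{B_{\rho/4}(y)}|\nabla B|^p\Big)^{1/p}\le C\Big(\fint_{B_\rho(y)}|B|^2\Big)^{1/2}+C\delta^2\le C\delta\rho^{-5/2}.
\]
By \eqref{eq:basic} this also bounds the oscillation of $w^2$ on $B_{\rho/4}(y)$, and \eqref{eq:pointwise} follows.
\end{proof}

\section{Level sets as Einstein trees}\label{sec:slices}

The goal of this section is the following inequality.

\begin{proposition}\label{prop:key}
There is $C$ such that $|\Theta(s)-\omega|\le C\,\Phi_*(\delta(s))$ for all large $i$ and all $s\in[r_i/2,1]$.
\end{proposition}

It suffices to prove this along a subsequence of an arbitrary sequence of scales. We rescale so that $s_i=1$, keep the notation of Lemma \ref{lem:pointwise}, and pass to subsequences freely.

\subsection{A good level set}
By \eqref{eq:pointwise} and a Vitali covering, $\int_{\mathcal A}\rho^{7p/2}|\nabla B|^p\le C\delta^p$. Since $w\le C$, the coarea formula provides a regular value of $b$ in $[0.9,1.1]$ whose level set $\Sigma$ satisfies
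\begin{equation}\label{eq:good}
\int_\Sigma\big(|B|^2+|w^2-\bar w^2|^2\big)\le C\delta^2,\qquad\int_\Sigma\rho^{7p/2}|\nabla B|^p\le C\delta^p .
\end{equation}
By \eqref{eq:mono}, moving to this level changes $\Theta$ by $O(\delta^2)$. After a further bounded rescaling we may assume $\Sigma=\{b=1\}$. The divergence theorem, applied to a cut-off of $\nabla b$ on $\{b<1\}$, gives
\begin{equation}\label{eq:area}
\int_{\Sigma\cap B_t(y)}w\le Ct^4 .
\end{equation}
Put
\[
h=\bar w^2g|_\Sigma,\qquad a=\delta^{8/13}.
\]
Since $\delta a^{-3/2}=\delta^{1/13}\to0$, we have $w\to1$ and $\rho|B|\to0$ uniformly on $\Sigma\cap\{\rho\ge a\}$.

The second fundamental form of $\Sigma$ is $wg+B/(2w)$. The Ricci identity for $\nabla b^2$ and \eqref{eq:basic} give $|\Rm(\cdot,\cdot)\nabla b^2|\le C(|\nabla B|+|B|)$. Hence on $\Sigma\cap\{\rho\ge a\}$ the Gauss equations give
\begin{gather}
|\Ric(h)-3h|\le C\big(|\nabla B|+|B|+|B|^2+|w^2-\bar w^2|+\delta^2\big),\nonumber\\
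\Scal(g|_\Sigma)=12w^2-3B(\nu,\nu)+O(|B|^2+\delta^2).\label{eq:scal}
\end{gather}
We estimate $\nabla B$ by \eqref{eq:good} and the other terms by \eqref{eq:pointwise}. Since $\frac32+\frac4p=\frac{13}8$, we obtain, for $y\in\Sigma$ and $a\le t\le\rho(y)/4$,
\begin{equation}\label{eq:sliceric}
t^2\Big(t^{-4}\int_{\Sigma\cap B_t(y)}|\Ric(h)-3h|^p\Big)^{1/p}\le C\delta t^{-13/8}=C(a/t)^{13/8}.
\end{equation}

\subsection{The bubble tree}
Let $y_i\in\Sigma_i$ and $a_i\ll t_i\ll1$, and consider $u_i=(b-1)/t_i$ on $(M_i,t_i^{-2}g_i,y_i)$. On bounded sets $\Delta u_i\to0$ uniformly. By \eqref{eq:morrey}, $\nabla^2u_i\to0$ and $|\nabla u_i|\to1$ in $L^2$. By the almost splitting theorem \cite{CC96}, a subsequence converges to a product $\RR\times N$, and $u_i$ converges to the first coordinate. We call $N$ the \emph{limit at $(y_i,t_i)$}. It has Euclidean volume growth.

On the regular set, $u_i$ converges in $C^{2,\alpha}$. So $(\Sigma_i,t_i^{-2}h_i)$ converges in $C^{1,\alpha}$ on compact subsets of the regular part of $N$. By \eqref{eq:sliceric} the Ricci tensors converge in $L^p$. Using harmonic coordinates on $\Sigma_i$, the convergence therefore holds in $W^{2,p}$. The same is true at the scale $t_i=1$, where the limit $N$ is the cross-section of the limit cone.

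We now select the vertices of a tree by the usual point picking, compare \cite{Ban,AC}. The root is the limit at scale $1$. Suppose that $N$ has been selected, at scale $\sigma_i$. Let $q\in N$ be a singular point, with group of order $k\ge2$, and let $\theta=\frac12(\frac1k+\frac1{k-1})$. Fix a closed ball about $q$ containing no other singular point, and let $U_i$ be the part of $\Sigma_i$ in a corresponding closed ball of $M_i$. Let $\epsilon_i>0$ be the least $t$ such that $\cV_y(t)\le\theta$ for some $y\in U_i$, and let $y_i$ be such a point. Volume convergence gives $\epsilon_i\ll\sigma_i$ and $y_i\to q$. Put $a_i'=\max(a_i,\epsilon_i)$.

Suppose $a_i'\ll t_i\ll\sigma_i$. In the limit at $(y_i,t_i)$, all volume ratios at the base point lie in $[1/k,\theta]$. The ratios of the tangent cones at that point and at infinity are reciprocals of integers, so they both equal $1/k$. Hence
\begin{equation}\label{eq:flatneck}
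\text{the limit at $(y_i,t_i)$ is a cone $\RR^4/\Gamma$ with $|\Gamma|=k$, pointed at its vertex.}
\end{equation}

If $\epsilon_i/a_i$ stays bounded, we call $q$ \emph{terminal}. Otherwise we may assume $a_i\ll\epsilon_i$, and we select the limit $N'$ at $(y_i,\epsilon_i)$ as a child of $N$. By the minimality of $\epsilon_i$, every point of $N'$ has volume density at least $\theta$. So the groups of its singular points have order less than $k$. Each limit has finitely many singular points, and therefore the process stops.

\subsection{Coordinates on the necks}
The next lemma adapts the neck estimates of \cite{BKN,Ban,Oz} to the error \eqref{eq:sliceric}. With the notation above, write $d=d(y_i,\cdot)$ and
\[
\mu_i(t)=(t/\sigma_i)^{1/2}+(a_i'/t)^{1/2}.
\]

\begin{lemma}\label{lem:coordinates}
There are $R$, $C$ and $\Gamma$ such that, for large $i$, a neighborhood of $\Sigma_i\cap\{Ra_i'\le d\le\sigma_i/R\}$ in $\Sigma_i$ has coordinates $x$ with values in $\RR^4/\Gamma$ satisfying
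\[
\tfrac12d\le|x|\le2d,\qquad|h_i-\Id|_2\le C\mu_i(|x|).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:flatneck}, if $R$ and then $i$ are large, each annulus $\Sigma_i\cap\{t/10\le d\le10t\}$ with $Ra_i'\le t\le\sigma_i/R$ is, after rescaling, as close as we wish in $W^{2,p}$ to an annulus in a flat cone. Moreover $\rho\ge ct$ on it.

\emph{Step 1: curvature decay.} Let
\[
K_i(t)=t^2\Big(t^{-4}\int_{\Sigma_i\cap\{t/8\le d\le8t\}}|\Rm(h_i)|^p\Big)^{1/p}.
\]
We claim that $K_i\le C\mu_i$ for $t$ in the above range. If not, choose $t_i$ where $K_i/\mu_i$ is at least half of its supremum, which tends to infinity. Since $K_i$ is bounded, $a_i'\ll t_i\ll\sigma_i$. Rescale by $t_i$, lift to $\RR^4\setminus\{0\}$, and set $T_i=\Rm(h_i)/K_i(t_i)$. In local $L^p$ averages, $|T_i|\le C(|x|^{-3/2}+|x|^{-5/2})$. By \eqref{eq:sliceric}, $\Ric(h_i)/K_i(t_i)\to0$ in $L^p_{\rm loc}$.

View $T_i$ as a $2$-form in its first two indices. The metrics converge to $\Id$ in $C^1$, so the Bianchi identities show that the Euclidean exterior derivative and divergence of $T_i$ tend to $0$ in $W^{-1,p}_{\rm loc}$. By ellipticity, $T_i$ subconverges strongly in $L^p_{\rm loc}$ to a nonzero tensor $T$ which is closed and divergence-free. Its components are harmonic, and the growth bound forces $T=|x|^{-2}T_0$ with $T_0$ constant. The divergence equation then says that $x^j(T_0)_{jklm}=0$ for all $x$. So $T=0$, a contradiction.

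\emph{Step 2: one annulus.} Rescale an annulus to unit size and lift it to $\RR^4$. Start from the orthonormal coframe $h^{1/2}dx$. By the implicit function theorem we can rotate it to a coframe $\vartheta$ whose connection form is in Coulomb gauge, with vanishing normal part on the boundary, as in \cite{Uhl}. Since the annulus has no first cohomology, this connection form is $O(K_i(t))$ in $W^{1,p}$. Then so is $d\vartheta$. Solve $d\beta=d\vartheta$ with $\beta=O(K_i(t))$ in $W^{2,p}$, and write $\vartheta-\beta=dx'$. All these choices can be made equivariantly, by normalization and averaging. In the coordinates $x'$, which are close to the original ones, $h_i-\Id=O(\mu_i(t))$ in $W^{2,p}$.

\emph{Step 3: patching.} Apply Step 2 at dyadic values of $t$. By the transformation law of the Christoffel symbols, the lifted transition map between consecutive charts is within $O(\mu_i(t))$ of an affine map in $W^{3,p}$. By averaging, we can take the affine map to intertwine the two group actions. It is then linear, since the groups fix no nonzero vector. We replace it by the orthogonal factor of its polar decomposition, which also intertwines the actions. Composing the charts successively with these orthogonal maps, we make every transition map $O(\mu_i(t))$-close to the identity. Interpolating with cut-off functions gives the coordinates.
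\end{proof}

\subsection{The truncated level set}
Divided by $\sigma_i$, the coordinates of Lemma \ref{lem:coordinates} subconverge to coordinates on a punctured neighborhood of $q$ in which the metric is $\Id+O(|x|^{1/2})$. If $q$ is not terminal, dividing by $\epsilon_i$ gives coordinates at infinity of the child, in which the metric is $\Id+O(|x|^{-1/2})$. In both cases $\Delta x=O(|x|^{-1\pm1/2})$. Solving a Poisson equation far out on the end gives harmonic coordinates $x+O(|x|^{1\pm1/2})$. In these, the Einstein equation gives the same decay for all derivatives.

At each terminal point $q$ we add a flat cone $\RR^4/\Gamma$ as a leaf. We give it a scale $\ell_i$ with
\[
a_i'\ll\ell_i\ll\min(\sigma_i,\delta_i^{4/7}),
\]
which is possible because $\frac8{13}>\frac47$. The regular parts of the selected limits, together with these leaves, form an Einstein tree. Its root has volume $\omega$. Define $L^i$ so that the numbers $\eps_v$ are the scales of the vertices. Then all $L^i_v\to\infty$.

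At each terminal point, remove the part of $\Sigma_i$ that lies inside the hypersurface $|x|=\ell_i$. Glue in the flat ball $\{|x|\le\ell_i\}/\Gamma$, and interpolate between $\Id$ and $h_i$ on $\ell_i\le|x|\le2\ell_i$. Denote the resulting closed orbifold by $(\hat\Sigma_i,\hat h_i)$, and its unmodified part by $\Sigma_i'\subset\Sigma_i$.

\begin{lemma}\label{lem:truncated}
There are $W^{3,p}$ diffeomorphisms $M_{L^i}\to\hat\Sigma_i$ under which
\[
\|\hat h_i-g_{L^i}\|_{2,\fm}\to0,\qquad\|\Ric(\hat h_i)-3\hat h_i\|_{0,r^{-2-\gamma}}\le C\delta_i .
\]
\end{lemma}

\begin{proof}
Let $R'$ be large. On the compact part of $N_v$ bounded by the spheres $|x|=1/R'$ and $|x|=R'$, use the maps that realize the $W^{2,p}$ convergence. For the added leaves these are given by the coordinates $x$. On the necks use the coordinates of Lemma \ref{lem:coordinates}. Near these spheres the two maps differ, at unit scale, by $O(R'^{-1/2})+o(1)$ in $C^1$. They do so also in $W^{3,p}$, by the transformation law of the Christoffel symbols. Interpolating gives a diffeomorphism onto $\hat\Sigma_i$. On the necks $\mu_i\le CR'^{-1/4}\fm$, and so $\limsup_i\|\hat h_i-g_{L^i}\|_{2,\fm}\le CR'^{-1/4}$. Now let $R'$ tend to infinity slowly with $i$.

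On $\Sigma_i'$ we have $\rho\ge cr$ and $r\gg a_i$, so the Ricci bound there follows from \eqref{eq:sliceric}, since $\frac{13}8<\gamma$. On the modified balls, $r^2|\Ric(\hat h_i)-3\hat h_i|_0\to0$, while $\delta_ir^{-\gamma}\ge1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
By Lemma \ref{lem:truncated} and Corollary \ref{cor:universal},
\begin{equation}\label{eq:E1}
\cE(\hat h)=6\omega+O(\Phi_*(\delta)).
\end{equation}
We compute $\cE(\hat h)$ in terms of $\Theta=\Theta(1)$. The modified balls contribute $O(\ell_i^2)=O(\delta^{8/7})$. On $\Sigma'$, the integrand with respect to the volume form of $g|_\Sigma$ is $\bar w^2\Scal(g|_\Sigma)-6\bar w^4$. By \eqref{eq:scal}, it equals
\[
9\bar w\big(w^3-\tfrac13wB(\nu,\nu)\big)-3\bar w^3w+O\big(|B|^2+|w^2-\bar w^2|^2+\delta^2\big),
\]
because the two expressions agree to first order at $w=\bar w$, $B=0$. By \eqref{eq:good} the error integrates to $O(\delta^2)$. The set $\Sigma\setminus\Sigma'$ lies in a fixed number of balls of radius $\delta^{4/7}$. By \eqref{eq:area}, \eqref{eq:good} and the Cauchy--Schwarz inequality, it contributes $O(\delta^2)$ to the integrals of $w$, $w^3$ and $w|B|$. With \eqref{eq:basic} we get
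\[
\cE(\hat h)=9\bar w\,\Theta-3\bar w^3\omega+O(\delta^{8/7}).
\]
By \eqref{eq:good} we also have $\Theta=\bar w^2\omega+O(\delta)$. So $\bar w$ is within $O(\delta)$ of $(\Theta/\omega)^{1/2}$, which is a critical point of $t\mapsto9t\Theta-3t^3\omega$. Therefore
\[
\cE(\hat h)=6\omega\,(\Theta/\omega)^{3/2}+O(\delta^{8/7}).
\]
Comparing with \eqref{eq:E1}, and using $\Phi_*(t)\ge t^{8/7}$, we obtain $\Theta=\omega+O(\Phi_*(\delta))$.
\end{proof}

\section{Uniqueness of tangent cones}\label{sec:uniqueness}

We return to the original scale of Theorem \ref{thm:seq}.

\subsection{Summing over the scales}
Let $J=J_i$ be defined by $2^{-J}\le r_i<2^{1-J}$. For $0\le j\le J$ write $\delta_j=\delta(2^{-j})$ and $\Theta_j=\Theta(2^{-j})$.

\begin{lemma}\label{lem:sum}
We have $\sum_{j=0}^{J}\delta_j\to0$ as $i\to\infty$.
\end{lemma}

\begin{proof}
Let $j\le k$. The Ricci terms at scales below $2^{-j}$ form a geometric series bounded by $C\kappa4^{-j}\le C\delta_j^2$. So \eqref{eq:mono} and Proposition \ref{prop:key} give
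\[
\sum_{l=j}^k\delta_l^2\le12(\Theta_k-\Theta_j)+C(\delta_j^2+\delta_k^2)\le C\big(\Phi_*(\delta_j)+\Phi_*(\delta_k)\big).
\]
For $t\in2^{\mathbb Z}$, let $n(t)$ be the number of indices $l$ with $t/2<\delta_l\le t$. Taking for $j$ and $k$ the first and the last of them, we find $n(t)t^2\le C\Phi_*(t)$. With $\delta_{\max}=\max_j\delta_j$, it follows that
\[
\sum_j\delta_j\le\sum_{t\le2\delta_{\max}}n(t)\,t\le C\sum_{t\le2\delta_{\max}}\frac{\Phi_*(t)}t\le C\int_0^{4\delta_{\max}}\frac{\Phi_*(t)}{t^2}\,dt .
\]
This tends to $0$, because $\delta_{\max}\to0$.
\end{proof}

\subsection{Identifying the cross-sections}
We shall move the regular part of $Y$ along the gradient lines of $b$. The next lemma keeps it away from the singularities. Let $v_4$ be the volume of the unit ball of $\RR^4$.

\begin{lemma}\label{lem:gap}
For each $\tau>0$ there is $c>0$ with the following property. Let noncollapsed $5$-manifolds with $|\Ric|\to0$ converge to a cone $C(Z)$, and let $z_i\to z\in\{1\}\times Z$. If $\Vol(B^Z_s(z))\ge(\frac12+\tau)v_4s^4$ for some $s\in[\tau,1]$, then $\liminf r_h(z_i)>c$.
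\end{lemma}

\begin{proof}
Otherwise there are examples $(Z_k,z_k)$ with $\liminf r_h\le1/k$. By the Bishop--Gromov inequality on $Z_k$, the volume bound holds at all smaller radii. Blow up at the scale $k^{-1/2}$ and take a diagonal subsequence. The limit is a product $\RR\times N$ with a singular base point, and the balls of $N$ about that point have volume at least $(\frac12+\tau)v_4s^4$ for all radii $s$. A tangent cone at infinity of $N$ is some $\RR^4/\Gamma$, and the volume bound forces $\Gamma$ to be trivial. Hence $N=\RR^4$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:seq}]
Let $Y_\epsilon$ be the complement of the open $\epsilon$-balls about the singular points of $Y$, with its intrinsic distance. For small $\epsilon$ its boundary is smooth and strictly concave. A small ball of $Y_\epsilon$ centered at a boundary point therefore has volume $\frac12v_4s^4+c's^5+O(s^6)$ with $c'>0$. By compactness there is $\tau>0$ such that every point of $Y_\epsilon$ is the center of a ball of some radius $s\in[\tau,1]$ with volume at least $(\frac12+\tau)v_4s^4$. Let $c$ be given by Lemma \ref{lem:gap}.

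Since $b$ converges in $C^2$ on the regular set of $C(Y)$, there are embeddings $\iota_i:Y_\epsilon\to\{b=1\}$ with $\iota_i^*g_i\to g_Y$ uniformly. By Lemma \ref{lem:gap}, $r_h>c$ on their images for large $i$. Let $\varphi_t$ be the flow of $-V$, where $V=b\nabla b/w^2$, so that $b\circ\varphi_t=e^{-t}b$. By \eqref{eq:basic},
\begin{equation}\label{eq:flow}
\nabla V=g+\tfrac12w^{-2}B-w^{-4}B(\nabla b)\otimes\nabla b .
\end{equation}
Let $t_i\le\log(1/r_i)$ be the largest time up to which the flow of $\iota_i(Y_\epsilon)$ stays in $\{r_h\ge cb\}$. On this set, \eqref{eq:pointwise} shows that $w\to1$ uniformly, so the flow is well defined. It also shows that $|B|\le C\delta_j$ where $\frac34\le2^jb\le\frac32$, with $C$ depending on $c$. By \eqref{eq:flow} and Lemma \ref{lem:sum}, the embeddings $f_i=\varphi_{t_i}\circ\iota_i$ satisfy
\[
e^{2t_i}f_i^*g_i\to g_Y\quad\text{uniformly on }Y_\epsilon .
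\]

Along a subsequence, $(M_i,e^{2t_i}g_i,x_i)$ converges to a cone $C(Z)$, and the $f_i$ converge to a $1$-Lipschitz map $f$ from $Y_\epsilon$ to the regular part of $Z$. The level sets converge in $C^1$ near its image, and the $f_i$ are injective. Hence
\begin{equation}\label{eq:volume}
\Vol(f(K))\ge\Vol(K)\quad\text{for all compact }K\subset Y_\epsilon .
\end{equation}
So every point of $f(Y_\epsilon)$ satisfies the hypothesis of Lemma \ref{lem:gap}. It follows that $r_h>cb$ on $f_i(Y_\epsilon)$ for large $i$. By maximality, $t_i=\log(1/r_i)$, and so $Z=Y'$.

Now let $\epsilon\to0$. The distance of $Y$ is induced by the length distance of its regular part. The maps $f$ therefore subconverge to a $1$-Lipschitz map $Y\to Y'$. By \eqref{eq:volume} its image is a closed set of volume at least $\Vol(Y)=\Vol(Y')$, so it is onto. The same argument, starting from $\{b=r_i\}$ and flowing along $+V$, gives a $1$-Lipschitz map from $Y'$ onto $Y$. A $1$-Lipschitz map from a compact metric space onto itself is an isometry. Applied to the composition, this shows that $Y$ and $Y'$ are isometric.
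\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems \ref{thm:local} and \ref{thm:infinity}]
Let $C(Y)$ and $C(Y')$ be tangent cones at a point of $X$, obtained from scales $s_j\to0$ and $s_j'\to0$. Passing to a subsequence, we may assume $s_j'\le s_j$. The volume density at the point determines the volume of the cross-section, so $\Vol(Y)=\Vol(Y')$. If $i(j)$ grows fast enough, the manifolds $(M_{i(j)},s_j^{-2}g_{i(j)})$, with suitable base points and with $r_j=s_j'/s_j$, satisfy the hypotheses of Theorem \ref{thm:seq}. Hence $Y$ and $Y'$ are isometric.

For tangent cones at infinity of a Ricci-flat manifold $(M,g)$, take scales $s_j\ge s_j'\to\infty$ and apply Theorem \ref{thm:seq} to $(M,s_j^{-2}g)$ in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:effective}]
Take counterexamples $(M_i,g_i,x_i,r_{0,i})$ with $\eta_i\to0$. Along a subsequence, $\cV_{x_i}$ converges to a positive constant uniformly on $[r_{0,i},1]$. So for all $t_i\in[r_{0,i}/\eta_i,\eta_i]$, the sublimits of $(M_i,t_i^{-2}g_i,x_i)$ are cones with the same volume ratio. Pass to a subsequence along which the limit for $t_i=\eta_i$ exists, and call it $C(Y)$. By assumption there are $t_i$ in the above range for which $B_{t_i}(x_i)$ is not $\eps t_i$-close to the ball of radius $t_i$ in $C(Y)$. This contradicts Theorem \ref{thm:seq}, applied to $\eta_i^{-2}g_i$ with $r_i=t_i/\eta_i$.
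\end{proof}

\appendix
\part{Appendix: Analysis on long necks}

\section{Proof of Proposition \ref{prop:neck}}\label{app:neck}

We solve the two limit problems, then the problem on a neck of complex length, and finally we expand the solution for real lengths. The ball $U$ is decreased only finitely many times.

\subsection{Function spaces and the linear operator}
In the coordinates $x=e^{-s}\theta$, with $\theta\in\Sp^3$,
\[
|x|^2\Delta=P:=\partial_s^2-2\partial_s+\Delta_{\Sp^3}.
\]
Let $s$ range over a half-line or over a polygonal path in $\CC$, with $\partial_s$ the complex derivative along the path. Write $f_l$ for the component of $f(s,\theta)$ in the spherical harmonics of degree $l$. Define
\[
[f]_0=\sum_l(1+l)^2\sup_s\|f_l\|_{L^2(\Sp^3)},\qquad[h]_2=\sum_l\sum_{j\le2}(1+l)^{4-j}\sup_s\|\partial_s^jh_l\|_{L^2(\Sp^3)} .
\]
The norm $[h]_2$ controls the norm $[\,\cdot\,]_0$ of the $2$-jet $j^2h$, taken with $\partial_s$ and the Killing fields of $\Sp^3$. In particular it controls the $C^2$ norm. Boundary values are measured by $\sum(1+l)^4\|\phi_l\|_{L^2}\le C\|\phi\|_{C^{5,\alpha}}$.

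We have $[ff']_0\le C[f]_0[f']_0$, with $C$ independent of the path. Indeed, if $j\le l$ then $f_jf'_l$ has components in at most $2j+1$ degrees, all at most $2l$, and $\|f_j\|_{L^\infty}\le C(1+j)\|f_j\|_{L^2}$. We can therefore substitute small functions into convergent power series.

In degree $l$, the solutions of $Ph=0$ are $e^{-ls}$ and $e^{(l+2)s}$. On a path from $0$ to $L$, a solution of $Ph=f$ is
\begin{equation}\label{eq:green}
h_l(s)=-\frac1{2l+2}\Big(\int_0^se^{-l(s-t)}f_l(t)\,dt+\int_s^Le^{-(l+2)(t-s)}f_l(t)\,dt\Big).
\end{equation}
On a half-line we say that a function is $O(e^{-\mu s})$ if its product with $e^{\mu s}$ has finite norm. Formula \eqref{eq:green}, with limits of integration moved to infinity where necessary, gives two isomorphisms between spaces of functions that decay at the rate $\frac12$.
\begin{itemize}
\item On the \emph{outer} half-line $s\ge0$, the map $(c,a)\mapsto(Pa,\ c+a(0))$ is an isomorphism, where $c$ is a constant matrix.
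\item On the \emph{inner} half-line $s'=L-s\ge0$, the map $b\mapsto(Pb,\ b(0))$ is an isomorphism.
\end{itemize}

\subsection{The limit problems}
The metric in the middle of the neck will be close to a constant matrix $S^{-2}$, where $S$ is symmetric and close to $\Id$. We adapt the coordinates to it. Let $d(s)=\min(\re s,\re(L-s))$, let $\zeta$ be a cut-off function equal to $0$ for $d\le2$ and to $1$ for $d\ge3$, and put
\[
x=e^{-s}\big(\Id+\zeta(s)(S-\Id)\big)\theta,\qquad g=S^{-2}+h .
\]
The entries of $g$ are still its components in the coordinates $x$. Equation \eqref{eq:neck} becomes
\begin{equation}\label{eq:N}
Ph=\cN(h).
\end{equation}
Here $\cN$ is a convergent power series in $j^2h$, $\lambda e^{-2s}$, $S-\Id$ and the derivatives of $(1-\zeta)(S-\Id)$ of order at most $2$, with coefficients depending on $\theta$. Where $\zeta=1$, the operator $(S^2)^{ab}\partial_a\partial_b$ is exactly $e^{2s}P$. So every term of $\cN$ is at least quadratic in $j^2h$, or contains the factor $\lambda e^{-2s}$, or is supported in $\{d\le3\}$ and contains both $S-\Id$ and $j^2h$. This expression makes sense for complex $S$, complex data and complex $s$.

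By the implicit function theorem and the first isomorphism, there is a unique small pair $(S,a_0)$, with $a_0=O(e^{-s/2})$, that solves \eqref{eq:N} on the outer half-line with $S^{-2}+a_0(0)=\Id+\phi_+$. We fix this $S$ from now on. By the second isomorphism, there is a unique small $b_0=O(e^{-s'/2})$ that solves \eqref{eq:N} with $\lambda=0$ on the inner half-line, with $S^{-2}+b_0(0)=\Id+\phi_-$. These objects are holomorphic in $y$ and of size $O(|y|)$. They define $g_+=S^{-2}+a_0$ and $g_-=S^{-2}+b_0$, which have the properties listed in (3). Statement (4) is the uniqueness just mentioned, with $S=\Id$, since six derivatives control the norm $[\,\cdot\,]_2$.

\subsection{Necks of complex length}
Fix a large real number $\ell$, and let $L\in\Omega_A$ with $|\re L-\ell|<1$. We work on the polygonal path with vertices $0$, $\ell/3$, $L-\ell/3$, $L$. The function $\re s$ increases along it. The middle segment has length at most $Ce^{\ell/30}$, and $d\ge\ell/3$ on it. Hence
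\[
e^{-d/10}|ds|\le C\,d(\re s),\qquad\int e^{-d/10}|ds|\le C .
\]
We use \eqref{eq:green} and correct the boundary values with multiples of $e^{-ls}$ and $e^{-(l+2)(L-s)}$. This solves the Dirichlet problem for $P$, with
\begin{equation}\label{eq:linear}
[k]_2\le C\,[e^{d/10}Pk]_0\qquad\text{if }k(0)=k(L)=0,
\end{equation}
where $C$ does not depend on $L$.

Let $h^0$ be the sum of $a_0(s)$ and $b_0(L-s)$, each cut off where its argument lies in $[\ell/3-1,\ell/3]$. It has the required boundary values. The structure of $\cN$ gives
\[
[e^{d/10}(Ph^0-\cN(h^0))]_0\le Ce^{-2\ell/15}
\]
and, for small $k_1,k_2$,
\[
[e^{d/10}(\cN(h^0+k_1)-\cN(h^0+k_2))]_0\le C\big(|y|+e^{\ell/20}([k_1]_2+[k_2]_2)\big)[k_1-k_2]_2 .
\]
By \eqref{eq:linear}, the contraction principle applies on the ball $[k]_2\le e^{-\ell/10}$ when $U$ is small and $A$ is large. It gives a solution $h=h^0+k$ of \eqref{eq:N} with the required boundary values, unique in this ball, and
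\begin{equation}\label{eq:k}
[k]_2\le Ce^{-2\ell/15}.
\end{equation}

Parametrize the middle segment affinely by a fixed interval. The fixed point equation for $Pk$ then depends holomorphically on $(L,y)$, and so does $j^2h$. Hence $D_\pm$ are bounded holomorphic maps with values in $C^0(\Sp^3)$. The same holds for $\mathcal I$, which is the integral along the path of $e^{-2s}$ times a bounded function. On $\{0<d<2\}$, $g$ solves the strongly elliptic equation \eqref{eq:neck} on a real annulus. By interior regularity, $D_\pm$ are bounded and holomorphic with values in every $C^{k,\alpha}$.

For real $L$, the solution does not depend on $\ell$, by uniqueness. By analytic continuation in $L$, the maps $D_\pm$ and $\mathcal I$ obtained from different values of $\ell$ therefore agree. They define bounded holomorphic maps on $\Omega_A\times U$.

Uniqueness also shows that the solution is real for real $(L,y)$ and equivariant under $O(4)$. Smooth dependence in the interior follows from elliptic regularity. The bounds in (1) follow from \eqref{eq:k}, the Schwarz lemma in $y$ and the Cauchy estimates, since $h^0$ does not depend on $L$ on the first segment. The limits in (3) follow from \eqref{eq:k}.

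\subsection{Expansions for real lengths}
It remains to expand $D_\pm$ and $\mathcal I$ as $L\to+\infty$. Everything constructed below is bounded and holomorphic in $y\in U$.

Let $\cH$ be the space of functions on a half-line which have an expansion $\sum_{n\ge1}e^{-ns}q_n(s)$ to all orders in the norms above. Here the $q_n$ are polynomials in $s$ whose coefficients are functions of $\theta$. The indicial roots of $P$ are integers. So by \eqref{eq:green}, if $a=O(e^{-s/2})$ and $Pa$ has such an expansion up to $O(e^{-\mu s})$ with $\mu\notin\mathbb Z$, then so does $a$. In that case $\cN(a)$ has an expansion up to $O(e^{-\mu's})$ for every $\mu'<\mu+\frac12$. By iteration, $a_0,b_0\in\cH$.

Let $E_+$ and $E_-$ be the linearizations of $\cN$ at $a_0$ and $b_0$ on the two half-lines. Their coefficients lie in $\cH$ and are small. So the two isomorphisms above persist for $P-E_\pm$, where on the outer half-line the operator is applied to $c+a$. The same iteration shows that sources in $\cH$ give solutions $a,b\in\cH$. No further smallness of $y$ is needed for this.

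By a \emph{term of order $n$} we mean a finite sum of functions on $[0,L]\times\Sp^3$ of the form
\[
e^{-nL}L^j\big(q(s)+a(s)+b(L-s)\big),\qquad q\text{ a polynomial},\quad a,b\in\cH .
\]
In what follows, we fix $N$ and work modulo $O(e^{-NL})$.

\emph{A product $a(s)b(L-s)$ with $a,b\in\cH$ is a sum of terms of order at least $1$.} To see this, write $a$ and $b$ as their expansions up to the exponent $N$, plus remainders $\tilde a$ and $\tilde b$. A product $e^{-ns}e^{-n'(L-s)}$ has order $\min(n,n')$. For $n'\le N$ we have $\tilde a(s)e^{-n'(L-s)}=e^{-n'L}\,e^{n's}\tilde a(s)$, and $e^{n's}\tilde a\in\cH$. The symmetric products are similar, and $\tilde a\tilde b=O(e^{-NL})$. It follows also that a product of terms of orders $n$ and $n'$ is a sum of terms of order at least $n+n'$.

\emph{Power series.} Let $H(\mathbf a,\mathbf b)$ be a convergent power series, where $\mathbf a(s)$ and $\mathbf b(L-s)$ are small vectors of elements of $\cH$. Apply Taylor's formula of order $2N$, first in $\mathbf a$ and then in $\mathbf b$. This writes $H$ as a finite sum of products of a function of $\mathbf a$ and a function of $\mathbf b$. The remainder is $O(e^{-NL})$, because $[\mathbf a\otimes\mathbf b]_0\le Ce^{-L/2}$. Consequently $H(\mathbf a,\mathbf b)$ equals $H(\mathbf a,0)+H(0,\mathbf b)-H(0,0)$ plus terms of order at least $1$.

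We apply this to $\cN$ and its derivatives at $a_0(s)+b_0(L-s)$. This function solves \eqref{eq:N} and the boundary conditions up to terms of order at least $1$. The linearization of \eqref{eq:N} at it is $P-E_+-E_-$, up to such terms.

\emph{Induction.} Suppose that, after adding terms of orders $1,\dots,n-1$, the errors in the equation and in the boundary conditions have order at least $n$. Consider a part $e^{-nL}L^j(q+a+b)$ of the error $Ph-\cN(h)$. Solve in turn
\[
Pq'=-q,\qquad(P-E_+)(c+a')=-a+E_+q',\qquad(P-E_-)b'=-b+E_-(q'+c).
\]
Here $q'$ is a polynomial, found separately in each spherical degree. The second and third equations are solved by the two isomorphisms, with the boundary values that cancel the boundary errors of order $n$, including those created by $q'$ and $c$. In the third equation we write $q'(s)=q'(L-s')$ and treat each power of $L$ separately. Now add $e^{-nL}L^j(q'+c+a'+b')$ to the approximate solution. The remaining contributions come from $E_-a'$ and $E_+b'$, from the values of $a'$ and $b'$ at the far ends, and from products with other terms of positive order. They all have order at least $n+1$.

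After finitely many steps we obtain a finite sum $h^{(N)}$ of terms which solves \eqref{eq:N} and the boundary conditions up to $O(e^{-NL})$. It satisfies $[h^{(N)}-h^0]_2=O(e^{-L/6})$, so it lies in the ball of the contraction for large $L$. The contraction estimate gives
\[
[h-h^{(N)}]_2=O(e^{-(N-1)L}).
\]
The values of a term at $s=1$ and $s=L-1$, and its integral over $[1,L-1]$, have expansions in the monomials $L^ke^{-nL}$. The integrand of $\mathcal I$ is a sum of terms, by the statement on power series. Since $N$ is arbitrary, $\mathcal I$ is a Dulac function and $D_\pm$ are Dulac maps with values in $C^0(\Sp^3)$. The maps $D_\pm$ are bounded in every $C^{k,\alpha}$. By interpolation and Lemma \ref{lem:dulac}(2), they are Dulac maps with values in every $C^{k,\alpha}$. This proves (2). \qed

\end{document}
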